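\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\abs}[1]{{\left| {#1} \right|}}
\newcommand{\p}[1]{{\left( {#1} \right)}}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Universality of zeta-functions at all scales above the mean spacing of the zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
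\maketitle

\begin{abstract}
We prove the Voronin universality theorem for compact sets that shrink towards the critical line. Let $\eta\to0$ and $\eta\log T\to\infty$. Then $\zeta(1/2+\eta z+it)$ approximates any nonvanishing analytic function on a compact subset of $\Re z>0$ with connected complement. The measure of the set of such $t\in[T,2T]$ is asymptotic to an explicit positive constant times $T/\sqrt{\log(1/\eta)}$. The result is unconditional and holds jointly for Dirichlet $L$-functions. The range of $\eta$ is best possible unless the Riemann hypothesis is false. As an application, the values of the zeta-function are dense on prescribed curves that approach the critical line from either side.
\end{abstract}

\section{Introduction}

\subsection{Voronin universality}

The theorem of Voronin \cite{Voronin}, in the form given to it by Bagchi \cite{Bagchi}, reads as follows.

\begin{thm}\label{Vor} (Voronin, Bagchi)
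Let $K$ be a compact subset of the strip $1/2<\Re s<1$ with connected complement. Let $f$ be continuous and nonvanishing on $K$ and analytic in its interior. For every $\varepsilon>0$, the set of $t\geq0$ with
$$\max_{s\in K}\abs{\zeta(s+it)-f(s)}<\varepsilon$$
has positive lower density.
\end{thm}

Andersson \cite{Andersson} asked how far the hypothesis on $f$ can be weakened, and showed that this is a question about approximation by nonvanishing polynomials. His argument moves an arbitrary compact set into the strip by shrinking it by a fixed factor. Here we ask how far the hypothesis on the position of $K$ can be weakened. We let the factor tend to zero with the height, while the set moves towards the critical line.

\subsection{The critical line}

On the critical line itself universality fails, see Garunk\v{s}tis--Steuding \cite{GS} and Andersson \cite{AnderssonNon}. Even the denseness of the values $\zeta(1/2+it)$ is a conjecture, due to Ramachandra; see Kowalski--Nikeghbali \cite{KN}. The basic result on this line is of a different kind (see \cite{RS2} for a proof).

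\begin{thm}\label{Sel} (Selberg)
If $t$ is uniformly distributed in $[T,2T]$, then $\log|\zeta(1/2+it)|/\sqrt{\frac12\log\log T}$ converges in law to a standard normal variable.
\end{thm}

Christ \cite{Christ} proposed to study the transition between Theorems \ref{Vor} and \ref{Sel} through the rescaled functions
\begin{gather}\label{resc}
z\mapsto\zeta(1/2+\eta z+it),\qquad \eta\to0 .
\end{gather}
A good deal is known about the value at a single point. Ha--Lee \cite{HaLee} compared the law of $\log\zeta(1/2+\eta+it)$ with that of a random Euler product for $\eta\geq(\log T)^{-\theta}$, $\theta<1/2$, and Lee \cite{Lee} extended this to within a power of $\log\log T$ of the scale $1/\log T$. Lester \cite{Lester} proved a Gaussian law for $\zeta'/\zeta$ when $\eta\log T\to\infty$. Saksman--Webb \cite{SW} described \eqref{resc}, as a generalized function on $\Re z=0$, in terms of Gaussian multiplicative chaos when $\eta\to0$ sufficiently slowly. We know of no earlier universality theorem for \eqref{resc} with a prescribed $\eta\to0$.

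\section{Universality up to the critical line?}

\subsection{The main results}

Let $\HH=\{z:\Re z>0\}$. Let $\gamma_1,\gamma_2,\ldots$ be independent standard complex Gaussian variables, so that $\E|\gamma_n|^2=1$, and put
$$G(z)=\sum_{n=1}^\infty\frac{\gamma_n}{\sqrt n}\p{\frac{z-1}{z+1}}^n,\qquad(z\in\HH).$$
This function is almost surely analytic on $\HH$. It is known from the theory of random unitary matrices \cite{HKO}. For a compact set $K\subset\HH$ and a continuous function $f$ on $K$ we define
$$\kappa(K,f,\varepsilon)=\frac1{2\pi}\int_{-\infty}^\infty\int_0^{2\pi}\PP\p{\max_{z\in K}\abs{e^{x+i\theta+G(z)}-f(z)}<\varepsilon}d\theta\,dx .$$

\begin{thm}\label{Main}
Suppose that $\eta=\eta(T)>0$ satisfies
\begin{gather}\label{range}
\eta\to0,\qquad \eta\log T\to\infty,\qquad (T\to\infty).
\end{gather}
Let $K\subset\HH$ be compact, let $f$ be continuous on $K$ and let $0<\varepsilon<\max_K|f|$. Then $\kappa(K,f,\varepsilon)$ is finite and
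\begin{multline*}
\lim_{T\to\infty}\frac{\sqrt{\pi\log(1/\eta)}}T\meas\left\{t\in[T,2T]:\max_{z\in K}\abs{\zeta\p{\tfrac12+\eta z+it}-f(z)}<\varepsilon\right\}\\=\kappa(K,f,\varepsilon).
\end{multline*}
The limit is positive if $K$ has connected complement and $f$ is nonvanishing on $K$ and analytic in its interior.
\end{thm}

The condition on $\varepsilon$ only says that the zero function is not an admissible approximation. No rate of growth is required of $\eta\log T$. A diagonal argument therefore shows that, in the last case of the theorem, the approximation is already possible with $\eta=A_0/\log T$ for a constant $A_0=A_0(K,f,\varepsilon)$. The next result shows that a universality theorem at a smaller scale, or on the other side of the line, would disprove the Riemann hypothesis.

\begin{thm}\label{Sharp}
Assume the Riemann hypothesis and let $K\subset\C$ be compact. Suppose either that
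\begin{enumerate}
\item[i)] $K$ has an interior point in $\HH$, $f(z)=e^{-2A_0z}$ with $A_0>0$ fixed, and $0<\eta\leq A_0/\log T$, or that
\item[ii)] $K$ has an interior point with negative real part, $f(z)=e^z$, and $0<\eta\leq1$.
\end{enumerate}
Then there is an $\varepsilon>0$ such that $\max_{z\in K}|\zeta(1/2+\eta z+it)-f(z)|\geq\varepsilon$ for all large $T$ and all $t\in[T,2T]$.
\end{thm}

\begin{proof}
We use a classical monotonicity property. By the Hadamard product and Stirling's formula, for bounded $\sigma\neq1/2$,
$$\frac{\partial}{\partial\sigma}\log|\zeta(\sigma+it)|=\sum_\rho\frac{\sigma-1/2}{|\sigma+it-\rho|^2}-\frac12\log t+O(1).$$
For large $t\asymp T$ this exceeds $-\log T$ if $\sigma>1/2$, and it is negative if $\sigma<1/2$. Let $F$ be the function \eqref{resc}, and choose $z,z+h\in K$ with $h>0$, both on the appropriate side of the imaginary axis. In case i) we get $|F(z+h)|\geq e^{-A_0h}|F(z)|$, and in case ii) we get $|F(z+h)|\leq|F(z)|$. In each case the inequality fails for every function sufficiently close to $f$.
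\end{proof}

We will prove the limit formula in Theorem \ref{Main} in a more general form. It allows several $L$-functions, and target functions of any size that is typical in Theorem \ref{Sel}.

\begin{thm}\label{Joint}
Let $\chi_1,\ldots,\chi_J$ be distinct primitive Dirichlet characters, where the character modulo $1$ is allowed. Let $K_j\subset\HH$ be compact, let $f_j$ be continuous on $K_j$ and let $0<\varepsilon_j<\max_{K_j}|f_j|$. Assume \eqref{range}, and let $y=y(T)\in\R^J$ satisfy $y/\sqrt{\log(1/\eta)}\to\upsilon\in\R^J$. Then the set $\cT$ of $t\in[T,2T]$ such that
$$\max_{z\in K_j}\abs{e^{-y_j}L\p{\tfrac12+\eta z+it,\chi_j}-f_j(z)}<\varepsilon_j,\qquad(1\leq j\leq J),$$
satisfies
$$\lim_{T\to\infty}\frac{(\pi\log(1/\eta))^{J/2}}T\meas\cT=e^{-|\upsilon|^2}\prod_{j=1}^J\kappa(K_j,f_j,\varepsilon_j).$$
\end{thm}

\subsection{Relating the constant to Mergelyan's theorem}

The remaining assertions of Theorem \ref{Main} are contained in the following result.

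\begin{thm}\label{Const}
Let $K\subset\HH$ be compact, $f$ continuous on $K$, and $0<\varepsilon<\max_K|f|$.
\begin{enumerate}
\item[i)] The constant $\kappa(K,f,\varepsilon)$ is finite, and the set where $\max_K|e^{x+i\theta+G}-f|=\varepsilon$ is a null set for $dx\,d\theta\,d\PP$.
\item[ii)] Suppose that $K$ has connected complement. Then $\kappa(K,f,\varepsilon)>0$ if and only if $\max_K|p-f|<\varepsilon$ for some polynomial $p$ without zeros on $K$.
\end{enumerate}
\end{thm}

\begin{proof}
i) Fix $G$ and consider a point where $|f|$ attains its maximum $m$. The inequality at this point confines $x$ to an interval of length $\log\frac{m+\varepsilon}{m-\varepsilon}$, so $\kappa$ is finite. The function $w\mapsto\max_K|we^G-f|^2$ is strictly convex on $\C$. Its level sets meet every line in at most two points, and so they have area zero.

ii) If $\kappa>0$, then some nonvanishing analytic function on $\HH$ is within $\varepsilon$ of $f$. We take for $p$ a Taylor polynomial of this function on a closed disc in $\HH$ that contains $K$.

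Conversely, let $p$ be given. Its zeros can be joined to infinity outside $K$, so $p$ has an analytic logarithm near $K$. By Runge's theorem there is a polynomial $q$ with $\max_K|e^q-f|<\varepsilon$. Write $q(z)=\sum_{n\geq 0} a_nw^n$, where $w=(z-1)/(z+1)$. The series converges for $|w|<1$, and $\max_K|w|<1$. If $n_0$ is large, the terms with $n>n_0$ are uniformly small on $K$ in this series, and with positive probability also in the series for $G$. Independently of this, $(x+i\theta,\gamma_1,\ldots,\gamma_{n_0}/\sqrt{n_0})$ lies in any given neighbourhood of $(a_0\bmod 2\pi i,a_1,\ldots,a_{n_0})$ on a set of positive measure. Hence $\kappa>0$.
\end{proof}

If $f$ is nonvanishing on $K$ and analytic in the interior, Mergelyan's theorem supplies the polynomial in ii). Thus Theorem \ref{Main} follows from Theorems \ref{Joint} and \ref{Const}.

\begin{rem}
The criterion in ii) is the one found in \cite[Theorem 4]{Andersson} for a fixed scale, so the class of target functions does not shrink as we approach the critical line. In particular $f$ may have zeros on the boundary of $K$ if the interior of $K$ is empty \cite{AnderssonLav} or a Jordan domain \cite{Andersson}. See Khrushchev \cite{Khrushchev} for further cases.
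\end{rem}

\subsection{Two complements}

\begin{cor}
Let $\alpha(t)=o(\log t)$ be a function that increases to infinity. Then the values $\zeta(1/2+\alpha(t)/\log t+it)$ are dense in $\C$. If $\alpha(t)=O(\sqrt{\log\log t})$, then so are the values $\zeta(1/2-\alpha(t)/\log t+it)$.
\end{cor}

For comparison, the Riemann hypothesis implies that the values on a fixed line $\Re s=\sigma<1/2$ are not dense \cite{GS}.

\begin{proof}
Since $\alpha(2^n)=o(n)$, there is a sequence $T\to\infty$ along which $\alpha(2T)-\alpha(T)\to0$. Put $\eta=\alpha(T)/\log T$ and $K=\{|z-1|\leq1/2\}$. Along this sequence $\alpha(t)/\log t\sim\eta$ on $[T,2T]$. The first claim follows from Theorem \ref{Main} with $f$ equal to a constant $a\neq0$.

For the second claim we use Theorem \ref{Joint} with $f=|a|$ and $y=-\alpha(T)$, along a subsequence for which $y/\sqrt{\log(1/\eta)}$ converges. Take $t_0\in\cT$ with $t_0\leq2T-1$. For $t_0\leq t\leq t_0+\eta/4$ the functional equation gives
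$$\zeta\p{\frac12-\frac{\alpha(t)}{\log t}+it}=\exp\p{-it\log\frac t{2\pi e}+\frac{\pi i}4}\p{|a|+O(\varepsilon)+o(1)}.$$
Since $\eta\log T\to\infty$, the first factor runs through the whole unit circle on this interval.
\end{proof}

Theorem \ref{Main} gives a limit for every admissible $\varepsilon$. In Theorem \ref{Vor} the density is known to exist for all but countably many $\varepsilon$, see the discussion in Lamzouri--Lester--Radziwi\l\l\ \cite{LLR}. These exceptions can also be removed.

\begin{thm}
The set in Theorem \ref{Vor} has a density for every $\varepsilon>0$.
\end{thm}

\begin{proof}
By Bagchi's limit theorem \cite{Bagchi}, $\zeta(s+it)$ converges in law, as an analytic function on the strip, to $F(s)=\prod_p(1-e^{i\theta_p}p^{-s})^{-1}$. Here the $\theta_p$ are independent and uniform, and $F$ has almost surely no zeros. It suffices to show that $\Psi=\max_K|F-f|^2$ equals $\varepsilon^2$ with probability zero.

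Fix $\theta_p$ for $p>7$. Then $\Psi$ is a Lipschitz function of $\theta=(\theta_2,\theta_3,\theta_5,\theta_7)$, so its gradient exists and vanishes at almost every point of $\{\Psi=\varepsilon^2\}$. At such a point let the maximum be attained at $s$. The smooth function $|F(s)-f(s)|^2$ of $\theta$ touches $\Psi$ from below, so its gradient vanishes too. This means that
$$\Im\frac{F(s)\overline{(F(s)-f(s))}}{p^se^{-i\theta_p}-1}=0,\qquad(p\leq7).$$
The numerator is nonzero, so the four numbers $p^se^{-i\theta_p}-1$ lie on a common line $e^{i\beta}\R$. Since $|p^s|>1$, this leaves two choices for each $\theta_p$, and they depend smoothly on $(s,\beta)$. Thus $\theta$ lies in a finite union of smooth images of a three-dimensional manifold, which is a null set.
\end{proof}

\section{Proof of Theorem \ref{Joint}}

Zero-density estimates allow one to replace $\zeta$ by a finite Euler product outside a set of relative measure about $\exp(-c\eta\log T)$. When $\eta\log T$ grows slowly, this set is far larger than the set $\cT$ that we want to measure. We therefore prove every estimate with a weight which keeps the Euler product at a prescribed size. We must also exclude that $L$ has the prescribed size while the Euler product does not. This is done by descending through the scales $2^n\eta$.

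Several tools come from other work. Blocks of primes with truncated exponentials are used in this way by Harper \cite{Harper} and Radziwi\l\l--Soundararajan \cite{RS1}. Mollifying just off the line follows \cite{RS2}. Conditioning by means of Dirichlet polynomials is a method of Arguin--Bourgade--Radziwi\l\l\ \cite{ABR}.

\subsection{Notation}

Put
$$\ell=\log T,\qquad A=\eta\ell,\qquad V=\log(1/\eta),\qquad B=\lfloor A^{1/5}\rfloor,\qquad Y=e^{B/\eta}.$$
Fix closed discs $D_1\subset D_2\subset D_3\subset\HH$, each in the interior of the next, such that the interior of $D_1$ contains all $K_j$ and the disc $|z-1|\leq1/2$. Let $\delta=\min_{D_3}\Re z$ and $r_0=4\max_{D_3}|z|$.

The constants $c,C>0$ and all implied constants may depend on the characters, on the discs and on parameters that are called fixed. They never depend on $T$, $\eta$ or $y$. Lemmas \ref{L1}--\ref{L5} hold for all $y\in\R^J$ as soon as $A$ and $V$ exceed such a constant. Note that any fixed negative power of $T$ is $O(e^{-B}\ell^{-C})$, and that $V\leq\log\ell$.

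Let $X_p$ be independent and uniform on the unit circle, and extend $X_n$ completely multiplicatively. For a function $\Phi$ of the $X_p$ we write $\E\Phi$ for its expectation. We write $\E_T\Phi$ for its mean over $t\in[T,2T]$ when $X_p=p^{-it}$, and $\PP_T$ for normalized measure on $[T,2T]$. The two $L^2$-norms are $\|\cdot\|$ and $\|\cdot\|_T$. Under $\E_T$ the symbol $L_j(z)$ means $L(1/2+\eta z+it,\chi_j)$, and under $\E$ it means
$$\sum_{n}\chi_j(n)X_nn^{-1/2-\eta z}=\prod_p\p{1-\chi_j(p)X_pp^{-1/2-\eta z}}^{-1},\qquad(z\in\HH).$$

A \emph{Dirichlet polynomial} is a finite linear combination of terms $X_m\overline{X_n}$ with $(m,n)=1$. Its \emph{height} is the largest $mn$ that occurs, and it is \emph{short} if the height is at most $T^{1/10}$. For height at most $H$ there are at most $H^2$ frequencies $\log(m/n)$, and they are $1/(2H)$-separated. The mean value theorem of Montgomery--Vaughan \cite{MV} gives
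\begin{gather}\label{mv2}
\|\Phi\|_T\ll\|\Phi\|,\qquad(\Phi\text{ of height at most }T).
\end{gather}
Every coefficient of $\Phi$ is bounded by $\E|\Phi|$, so termwise integration gives
\begin{gather}\label{mv1}
\E_T\Phi=\E\Phi+O(T^{-1/2}\E|\Phi|),\qquad(\Phi\text{ short}).
\end{gather}

A \emph{prime sum} is a sum $Z=\sum_pZ_p$, where $Z_p$ is a bounded function of $X_p$ with mean zero. If $v=\sum_p\sup|Z_p|^2$, then Hoeffding's inequality gives
\begin{gather}\label{hoef}
\E|Z|^{2n}\leq(Cnv)^n,\qquad \E e^{b|Z|}\leq4e^{Cb^2v},\qquad(n\geq1,\ b>0).
\end{gather}

We divide the primes into the blocks
$$I_k=\{p:2^{-k-1}\log Y<\log p\leq2^{-k}\log Y\},\qquad(k\in\Z),$$
and ignore the empty ones. We have $\sum_{p\in I_k}1/p\ll1$. For $k\geq0$ let $\lambda_k=B+k$ and
$$P_{j,k}(z)=\sum_{p\in I_k}\sum_{\nu=1}^{\lambda_k}\frac{(\chi_j(p)X_pp^{-1/2-\eta z})^\nu}\nu,\qquad P_j=\sum_{k\geq0}P_{j,k}.$$
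Let $S\in\R^J$ have the coordinates $S_j=\Re P_j(1)$. We write $S[\eta']$ for the same vector constructed with $\eta'$ in place of $\eta$. The size of a block is measured by
$$N_k=\Big(\sum_j\iint_{D_3}|P_{j,k}(x+ix')|^2\,dx\,dx'\Big)^{1/2}.$$
By subharmonicity $\max_{D_2}|P_{j,k}|\ll N_k$. By \eqref{hoef} and Minkowski's inequality $\E N_k^{2n}\leq(Cn)^n$, and hence $\E e^{bN_k}\ll e^{Cb^2}$. Define
\begin{gather*}
\rho_k=\exp\big(\sqrt B\,N_k-\lambda_k^2\big),\qquad W=\prod_{k\geq0}(1+\rho_k),\\
U_k=(N_k/\lambda_k)^{2\lambda_k},\qquad U=\sum_{k\geq0}U_k .
\end{gather*}
For each fixed integer $r\geq1$ the bounds for $N_k$ give
\begin{gather}\label{rhoU}
\E\rho_k^r+\E U_k^r\ll e^{-4\lambda_k}.
\end{gather}
Let $\cN$ be the event that $N_k\leq\lambda_k$ for all $k\geq 0$. Then
\begin{gather}\label{good}
W=1+O(e^{-B})\ \text{ on }\cN,\qquad U\geq1\ \text{ outside }\cN.
\end{gather}
A superscript $>k$ means that only the blocks $I_i$ with $i>k$ are used.

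Finally we introduce the weight. Let
$$\phi(u)=\frac{\sin^2(u/4)}{u^2}+\frac{\cos^2(u/4)}{(u-2\pi)^2},\qquad\omega(x)=\prod_{j=1}^J\phi(x_j)^2,\qquad\Omega=\omega(S-y).$$
Then $\phi(u)\asymp(1+u^2)^{-1}$ on $\R$. We have $\phi(u)=\int\hat\phi(\xi)e^{i\xi u}d\xi$, where $\hat\phi$ is continuous, piecewise smooth and supported in $[-1/2,1/2]$. With the same normalization $\hat\omega$ is continuous and supported in $[-1,1]^J$.

\subsection{The random model}

If $Z$ is a real random variable with $|Z|\leq1$ and $Z'$ is an independent copy, then $|\E e^{iZ}|^2=\E\cos(Z-Z')$. Thus
\begin{gather}\label{cf}
|\E e^{iZ}|\leq\exp(-c\operatorname{Var}Z).
\end{gather}

\begin{lem}\label{L1}
Fix $r\geq1$. Let $Z$ be a prime sum with $Z_p\ll h_kp^{-1/2}$ for $p\in I_k$, where $0\leq h_k\leq1$ and $h=\sum_{k\in\Z}h_k<\infty$. Then
\begin{gather}
\E\big[\Omega W^re^{\Re Z}\big]\ll e^{Ch}V^{-J/2},\label{a1}\\
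\E\big[\Omega W^rU\big]\ll e^{-B}V^{-J/2},\label{a2}\\
\E\big[\omega(S^{>k}-y)(W^{>k})^r\big]\ll(k+1)^{J/2}V^{-J/2},\qquad(k\geq0).\label{a3}
\end{gather}
\end{lem}

\begin{proof}
Let $S^{(k)}$ and $Z^{(k)}$ be the contributions of $I_k$ to $S$ and $Z$. Let $p_0$ be a large constant. There are $\gg V$ blocks whose defining intervals lie in $[p_0,e^{1/\eta}]$. For such a block and $\xi\in[-1,1]^J$, the bound \eqref{cf} and the prime number theorem in progressions give
$$\big|\E e^{i\xi\cdot S^{(k)}}\big|\leq\exp\Big(-c\sum_{p\in I_k}\frac1p\Big|\sum_j\xi_j\chi_j(p)\Big|^2\Big)\leq e^{-c'|\xi|^2}.$$
If $w_k\geq0$ depends only on the block $I_k$, then
$$\big|\E w_ke^{i\xi\cdot S^{(k)}}\big|\leq\big|\E e^{i\xi\cdot S^{(k)}}\big|+\E|w_k-1|.$$
We multiply over $k$ and integrate against $|\hat\omega(\xi)|$. This gives
\begin{gather}\label{prod}
\E\Big[\Omega\prod_kw_k\Big]\ll V^{-J/2}\prod_k\big(1+C\,\E|w_k-1|\big),
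\end{gather}
where infinite products are covered by Fatou's lemma.

For \eqref{a1} take $w_k=(1+\rho_k)^r\exp(\Re Z^{(k)})$, with $\rho_k=0$ for $k<0$. By \eqref{hoef}, \eqref{rhoU} and the Cauchy--Schwarz inequality, $\E|w_k-1|$ is $O(h_k+e^{-\lambda_k})$ for $k\geq0$ and $O(h_k)$ for $k<0$. For \eqref{a2} take $Z=0$ and multiply one factor $w_k$ by $e^{\lambda_k}U_k$. Its mean remains bounded by \eqref{rhoU}, so $\E[\Omega W^rU_k]\ll e^{-\lambda_k}V^{-J/2}$, and we sum over $k$. If $k+1\leq cV$ with $c$ small, then $\gg V$ of the above blocks have index greater than $k$, and \eqref{a3} follows in the same way. Otherwise \eqref{a3} follows from $\omega\ll1$ and \eqref{rhoU}.
\end{proof}

We record two consequences. Write $u=\eta\log p$. First let $Z$ be one of
\begin{gather}\label{Zs}
P_j(z)-P_j(1)\quad(z\in D_2),\qquad\qquad S_j[\eta/2]-S_j .
\end{gather}
Then $Z_p\ll p^{-1/2}(\min(u,e^{-\delta u})+p^{-1/2})$, so we may take $h\ll1$. Applying \eqref{a1} to $\pm Z$ and $\pm iZ$, we get for fixed $m$
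\begin{gather}\label{mom}
\E\big[\Omega W^r|Z|^{2m}\big]\ll V^{-J/2}.
\end{gather}
Next let $Z=2\log L_j(z)-2P_j(w)$, where $\Re z\geq1/A$ and $w\in D_2$. Then
$$Z_p\ll p^{-1/2}\big(\min((1+|z|)u,\,e^{-u/A})+p^{-1/2}\big),$$
so we may take $h\ll\log(A+A|z|)$. Hence
\begin{gather}\label{crude}
\E\big[\Omega W^r|L_j(z)e^{-P_j(w)}|^2\big]\ll(A+A|z|)^CV^{-J/2}.
\end{gather}

\subsection{Replacing the weight by a Dirichlet polynomial}

Call $\Lambda$ \emph{admissible} if it is a linear combination of boundedly many values $P_j(z)$ and $\overline{P_j(z)}$, $z\in D_2$, with bounded coefficients. Its part $\Lambda_k$ from $I_k$ is $O(N_k)$, so $4|\Lambda_k|\leq\sqrt BN_k$. Put
$$\exp_*(\Lambda)=\prod_{k\geq0}\ \sum_{0\leq n<\lambda_k^2}\frac{\Lambda_k^n}{n!}.$$
Since $|e^{-x}\sum_{n<d}x^n/n!-1|\leq e^{4|x|-d}$ for all $x\in\C$, we have everywhere
\begin{gather}\label{exp}
\abs{e^{-\Lambda}\exp_*(\Lambda)-1}\leq W-1 .
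\end{gather}
Define the Dirichlet polynomial
$$Q=\prod_{j=1}^J\int\hat\phi(\xi)e^{-i\xi y_j}\exp_*(i\xi S_j)\,d\xi .$$
Its $j$th factor differs from $\phi(S_j-y_j)$ by $\int\hat\phi(\xi)\psi(\xi)e^{i\xi(S_j-y_j)}d\xi$, where $\psi(\xi)=e^{-i\xi S_j}\exp_*(i\xi S_j)-1$. By \eqref{exp} the entire function $\psi$ is bounded by $W-1$ on the complex disc $|\xi|\leq2$. Cauchy's estimates and two integrations by parts show that the difference is $O((W-1)\phi(S_j-y_j))$. Therefore
\begin{gather}\label{Q}
|Q|^2=\Omega\big(1+O(W^{2J}-1)\big).
\end{gather}
In particular $|Q|^2\ll\Omega W^{2J}$ everywhere, and $|Q|^2\asymp\Omega$ on $\cN$.

Each of $Q$, $U$, $S_j$, $\exp_*(\Lambda)$ and the sums \eqref{Zs} has a height whose logarithm is
$$\ll\sum_{k\geq0}\lambda_k^32^{-k}\log Y\ll B^4/\eta\leq A^{-1/5}\ell .$$
Hence any product of boundedly many of them and their conjugates is short. Put
$$\Theta=\max_j\max_{z\in D_1}|P_j(z)-P_j(1)|+\big|S[\eta/2]-S\big|.$$

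\begin{lem}\label{L2}
For fixed $m$ and real-valued admissible $\Lambda$ we have
\begin{gather}
\E_T\Omega\ll V^{-J/2},\qquad\E_T[\Omega\one_{\cN^c}]\ll e^{-B}V^{-J/2},\label{b1}\\
\E_T[\Omega\one_\cN\Theta^{2m}]\ll V^{-J/2},\label{b2}\\
\E_T[\Omega e^{i\Lambda}]=\E[\Omega e^{i\Lambda}]+O(e^{-B}V^{-J/2}).\label{b3}
\end{gather}
\end{lem}

\begin{proof}
On $\cN$ we replace $\Omega$ by $|Q|^2$ and use \eqref{mv1} and \eqref{Q}. Then \eqref{a1} gives $\E_T[\Omega\one_\cN]\ll V^{-J/2}$, and \eqref{mom} gives $\E_T[\Omega\one_\cN|Z|^{2m}]\ll V^{-J/2}$ for the sums \eqref{Zs}. Integration over $z\in D_2$ and subharmonicity give \eqref{b2}.

Outside $\cN$, let $k$ be the largest index with $N_k>\lambda_k$. Then $U_k\geq1$, and \eqref{Q} for the blocks of larger index gives $\omega(S^{>k}-y)\ll|Q^{>k}|^2$. Since $\omega(x+x')\ll\omega(x)(1+|x'|^2)^{2J}$, it follows that
$$\Omega\one_{\cN^c}\ll\sum_{k\geq0}|Q^{>k}|^2\cdot\big(1+|S-S^{>k}|^2\big)^{2J}U_k .$$
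The right-hand side is short and nonnegative, so by \eqref{mv1} we may bound its mean in the random model. There the two factors are independent. The first is bounded by \eqref{a3}, and the second has mean $O((k+1)^{2J}e^{-2\lambda_k})$ by \eqref{hoef} and \eqref{rhoU}. Summing over $k$ completes the proof of \eqref{b1}.

For \eqref{b3} let $\Phi=|Q|^2\exp_*(i\Lambda)$. By \eqref{good}, \eqref{exp} and \eqref{Q},
$$|\Phi-\Omega e^{i\Lambda}|\ll e^{-B}\Omega+\Omega\one_{\cN^c}+|Q|^2\big(1+|\exp_*(i\Lambda)|^2\big)U .$$
The last term is short, nonnegative and $O(\Omega W^{2J+2}U)$. By Lemma \ref{L1}, \eqref{b1} and \eqref{mv1}, the right-hand side has mean $O(e^{-B}V^{-J/2})$ under both $\E$ and $\E_T$. It remains to apply \eqref{mv1} to $\Phi$.
\end{proof}

\subsection{Bringing in the $L$-functions}

\begin{lem}\label{L3}
Let $\Phi_1,\Phi_2$ be short, let $|z|\leq r_0+1$ and suppose that $a=A\Re z\geq2$. Put $z_0=1/A+i\Im z$. For every fixed $m$,
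\begin{multline*}
\|L_j(z)\Phi_1+\Phi_2\|_T\ll\|L_j(z)\Phi_1+\Phi_2\|+T^{-1/10}\|\Phi_1\|\\
+e^{-a/2}\int_{-\infty}^\infty\frac{\|L_j(z_0+iv/A)\Phi_1\|}{(1+|v|)^m}\,dv .
\end{multline*}
\end{lem}

\begin{proof}
Let $\chi=\chi_j$ have conductor $q$, and write $s=\sigma+i\tau=1/2+\eta z+it$. We use the approximate functional equation (Lavrik \cite{Lavrik}; for $\zeta$ see \cite[Chapter IV]{Titchmarsh}) in the following form. If $1/2\leq\sigma\leq3/4$, $\tau\asymp T$, $T^{0.6}\leq x\leq T^{0.7}$ and $2\pi xx'=q\tau$, then
$$L(s,\chi)=\sum_{n\leq x}\frac{\chi(n)}{n^s}+\Delta(s)\sum_{n\leq x'}\frac{\overline{\chi(n)}}{n^{1-s}}+O(T^{-1/10}),$$
where the factor $\Delta(s)$ of the functional equation is $O(T^{1/2-\sigma})=O(e^{-a})$.

For a function $h$ let
$$\cD[h]=\sum_n\chi(n)X_nn^{-1/2-\eta z_0}h\p{\frac{\log n}\ell}.$$
Fix a smooth decreasing function $g$ with $g(u)=1$ for $u\leq0.6$ and $g(u)=0$ for $u\geq0.7$. We put $x=T^u$ and average with respect to $-g'(u)\,du$. After conjugating the second sum we obtain
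$$\big|L(s,\chi)-\cD[h^*]\big|\ll\big|\cD[h_b]\big|+T^{-1/10},$$
where $b=\log(q\tau/2\pi)/\ell\in[0.99,1.01]$ and
$$h^*(u)=e^{-(a-1)u}g(u),\qquad h_b(u)=e^{(a+1)u-a}\big(1-g(b-u)\big).$$
The dependence of $b$ on $t$ is removed by the inequality
$$|\cD[h_b]|^2\ll\int_{0.99}^{1.01}\big(|\cD[h_\beta]|^2+|\cD[\partial_\beta h_\beta]|^2\big)d\beta .$$
These sums have height at most $T^{0.7}$. After multiplication by $\Phi_1$ we can therefore pass to the random model by \eqref{mv2}. In that model $\cD[h^*]=L_j(z)-\cD[\tilde h]$, where $\tilde h(u)=e^{-(a-1)u}(1-g(u))$.

It remains to bound $\|\cD[h]\Phi_1\|$ for $h=\tilde h$, $h_\beta$ and $\partial_\beta h_\beta$. The first function is supported in $u\geq0.6$ and the others in $u\leq0.41$. Hence they are Schwartz functions on $\R$, and each of their seminorms is $O(e^{-a/2})$. So $h(u)=\int\check h(v)e^{-iuv}dv$ with $\check h(v)\ll e^{-a/2}(1+|v|)^{-m}$. Then $\cD[h]=\int\check h(v)L_j(z_0+iv/A)\,dv$ in $L^2$, and Minkowski's inequality finishes the proof.
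\end{proof}

Let $H_A=\{z:\Re z>3/A,\ |z|<r_0\}$.

\begin{lem}\label{L4}
We have
\begin{gather}
\E_T\Big[\Omega\one_\cN\max_{D_1}\big|L_je^{-P_j}-1\big|^2\Big]\ll e^{-cB}V^{-J/2},\label{c1}\\
\E_T\Big[\Omega\one_\cN\,e^{-2S_j}\sup_{H_A}|L_j|^2\Big]\ll A^CV^{-J/2}.\label{c2}
\end{gather}
\end{lem}

\begin{proof}
For $w\in D_2$ let $M=\exp_*(-P_j(w))$. We apply Lemma \ref{L3} with $\Phi_1=QM$. By \eqref{exp} and \eqref{Q} we have $|\Phi_1|^2\ll\Omega W^{2J+2}|e^{-P_j(w)}|^2$. Thus \eqref{a1}, with $h\ll\log\ell$, gives $\|\Phi_1\|\ll\ell^C$, and the second term in Lemma \ref{L3} is negligible. If $m$ is large, \eqref{crude} shows that the third term is $O(e^{-a/2}A^CV^{-J/4})$.

For \eqref{c2} take $w=1$ and $\Phi_2=0$. The first term is also bounded by \eqref{crude}. On $\cN$ we have $|M|\asymp e^{-S_j}$, so
$$\E_T\big[\Omega\one_\cN e^{-2S_j}|L_j(z)|^2\big]\ll A^CV^{-J/2},\qquad(\Re z\geq2/A,\ |z|\leq r_0+1).$$
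We integrate over these $z$ and use subharmonicity on discs of radius $1/A$.

For \eqref{c1} take $z=w\in D_2$ and $\Phi_2=-Q$, so that $a\geq\delta A$. In the random model let $L^+$ be the part of the Euler product of $L_j(z)$ with $p>Y$. It is independent of $Q$, $W$ and $M$, and
$$\E|L^+-1|^2\ll\sum_{p>Y}p^{-1-2\delta\eta}\ll e^{-\delta B}.$$
The prime powers omitted from $P_j$ give $L_j(z)e^{-P_j(z)}=L^+(1+O(2^{-B/2}))$. By \eqref{exp},
$$|L_j(z)M-1|\ll|L^+-1|+|L^+|\big(W-1+2^{-B/2}\big).$$
By \eqref{good} we have $(W-1)^2\ll e^{-B}+W^2U$. Hence \eqref{a1} and \eqref{a2} give $\|Q(L_j(z)M-1)\|^2\ll e^{-cB}V^{-J/2}$. By Lemma \ref{L3} the same bound holds for $\|\cdot\|_T^2$. On $\cN$ we have $|L_j(z)e^{-P_j(z)}-1|\ll|L_j(z)M-1|+e^{-B}$. Integration over $D_2$ and subharmonicity give \eqref{c1}.
\end{proof}

\subsection{Small values}

The next lemma compares $\log|L_j|$ with $S_j$ at points that may be much closer to the critical line than $\eta$.

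\begin{lem}\label{L5}
Let $z_1,\ldots,z_J$ satisfy $\Re z_j\geq4/A$ and $|z_j|\leq r_0/2$. Let $\cH$ be the set of $t\in\cN$ such that $\Theta\leq A$ and, for every $j$,
$$\max_{D_1}\big|L_je^{-P_j}-1\big|\leq1/A,\qquad\big|\log|L_j(z_j)|-S_j\big|\leq A^4 .$$
For every fixed $m$ we have, uniformly in $y$ and the $z_j$,
$$\PP_T\big(|S-y|\leq1,\ t\notin\cH\big)\ll A^{-m}V^{-J/2}.$$
\end{lem}

\begin{proof}
We have $\Omega\gg1$ when $|S-y|\leq1$. By Lemmas \ref{L2} and \ref{L4} and Markov's inequality, we may restrict attention to those $t\in\cN$ for which $|S-y|\leq1$ and, for every $j$,
\begin{gather}\label{reg}
\Theta\leq A,\qquad\max_{D_1}\big|L_je^{-P_j}-1\big|\leq1/A,\qquad\sup_{H_A}|L_j|\leq e^{S_j+A}.
\end{gather}
Fix $j$. It suffices to bound the measure of the set $E$ of such $t$ with $\log|L_j(z_j)|<S_j-A^4$.

Divide $[T,2T]$ into intervals of length between $\eta/4$ and $\eta/2$. Let $I$ be one of them that contains a point $t_0\in E$. Changing $t$ by $\eta v$ has the same effect as changing $z$ by $iv$. Thus $\Theta(t_0)\leq A$ implies $|S-y|\ll A$ on all of $I$. Covering this ball by unit balls and using \eqref{b1}, we see that the intervals that meet $E$ have total length $O(A^JV^{-J/2}T)$. It is therefore enough to show that the set
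$$F=\{z_j+i(t-t_0)/\eta:t\in E\cap I\}$$
has linear measure $b\ll e^{-A}$.

Suppose that $b>0$, and consider
$$u(z)=S_j(t_0)+A-\log\abs{L(1/2+\eta z+it_0,\chi_j)}.$$
By \eqref{reg} this function is nonnegative and superharmonic on $H_A$, and $u(1)\leq A+1$. Since $|S_j(t)-S_j(t_0)|\leq2$ for $t\in E$, we have $u\geq A^4$ on $F$.

The Green function of $H_A$ satisfies $g(z,w)\leq\log(2r_0/|z-w|)$. Points $w\in F$ have $|w|\leq3r_0/4$ and lie at distance at least $1/A$ from the straight part of the boundary, so $g(1,w)\gg1/A$. Choose a compact subset of $F$ of length at least $b/2$, and let $\Pi$ be the Green potential of normalized length on it. Then $\Pi\leq\log(C/b)$ everywhere and $\Pi(1)\gg1/A$. The maximum principle gives $u\geq A^4\Pi/\log(C/b)$ on $H_A$. At $z=1$ this yields $\log(C/b)\gg A^2$, as required.
\end{proof}

From now on we assume the hypotheses of Theorem \ref{Joint}.

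\begin{lem}\label{L6}
We have
$$\lim_{R\to\infty}\limsup_{T\to\infty}V^{J/2}\,\PP_T\big(t\in\cT,\ |S-y|>R\big)=0 .$$
\end{lem}

\begin{proof}
Let $|f_j|$ attain its maximum at $z_j\in K_j$. Since $\varepsilon_j<|f_j(z_j)|$, we have
\begin{gather}\label{size}
\log\abs{L(1/2+\eta z_j+it,\chi_j)}=y_j+O(1),\qquad(t\in\cT).
\end{gather}
Choose $n_1$ with $V\leq2^{n_1}<2V$. For $0\leq n\leq n_1$ put $\eta_n=2^n\eta$ and $A_n=2^nA$. Then $\log(1/\eta_n)\sim V$ uniformly in $n$. Let $\cH_n$ be the set in Lemma \ref{L5} for the scale $\eta_n$ and the points $2^{-n}z_j$. These points are allowed, since their real parts are at least $\delta A/A_n\geq4/A_n$. For every $n$ they correspond to the values in \eqref{size}.

Let $n<n_1$ and $t\in\cT\cap\cH_{n+1}$. By \eqref{size} we have $|S[\eta_{n+1}]-y|\ll A_n^4$. The bound for $\Theta$ at the scale $\eta_{n+1}$ then gives
\begin{gather}\label{ball}
|S[\eta_n]-y|\ll A_n^4 .
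\end{gather}
For $n=n_1$ the bound \eqref{ball} holds outside a set of $\PP_T$-measure $O(V^{-J})$. Indeed $A_{n_1}\geq V$ and $|y|\ll\sqrt V$, while $\E_T|S[\eta_{n_1}]|^{2J}\ll V^J$ by \eqref{mv1} and \eqref{hoef}.

For $t\in\cT\setminus\cH_0$ consider the largest $n\leq n_1$ with $t\notin\cH_n$. We cover the ball \eqref{ball} by $O(A_n^{4J})$ unit balls and use Lemma \ref{L5} with $m=4J+1$. This gives
$$\PP_T(\cT\setminus\cH_0)\ll V^{-J}+\sum_{n\geq0}A_n^{-1}V^{-J/2}=o(V^{-J/2}).$$

On $\cT\cap\cH_0$ we have $\Re P_j(z_j)=y_j+O(1)$ by \eqref{size}, and so $|S-y|\ll1+\Theta$. For large $|x|$, the estimate \eqref{b2} with $m=J$ and with $y+x$ in place of $y$ shows that
$$\PP_T\big(t\in\cT\cap\cH_0,\ |S-y-x|\leq1\big)\ll|x|^{-2J}V^{-J/2}.$$
Summing over the points $|x|\geq R-1$ of a sufficiently fine lattice gives $O(R^{-J}V^{-J/2})$.
\end{proof}

\subsection{The limit law}

Let $\nu_T$ be the measure $(\pi V)^{J/2}\Omega\,d\PP_T$, and let $G_1,\ldots,G_J$ be independent copies of $G$.

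\begin{lem}\label{L7}
The image of $\nu_T$ under the map
$$t\mapsto\big(S-y,\ (\Im P_j(1))_j,\ (P_j-P_j(1))_j\big)\in\R^J\times(\R/2\pi\Z)^J\times\prod_jC(K_j)$$
converges weakly to the product of the measure $e^{-|\upsilon|^2}\omega(x)\,dx$, normalized Haar measure, and the law of $(G_j)_j$.
\end{lem}

\begin{proof}
The last coordinate is asymptotically tight by \eqref{b1}, \eqref{b2} and Montel's theorem. By L\'evy's continuity theorem it remains to treat the characteristic functions of the finite-dimensional distributions. Fix $\xi_0\in\R^J$, $n\in\Z^J$ and a finite sum
$$\Lambda'=\Re\sum_{j,l}\alpha_{jl}\big(P_j(w_l)-P_j(1)\big),\qquad(\alpha_{jl}\in\C,\ w_l\in D_1).$$
Put $\Lambda(\xi)=\xi\cdot S+\sum_jn_j\Im P_j(1)+\Lambda'$. By \eqref{b3} and Fourier inversion,
\begin{gather}\label{char}
\int e^{i\Lambda(\xi_0)-i\xi_0\cdot y}\,d\nu_T=(\pi V)^{J/2}\int\hat\omega(\xi-\xi_0)e^{-i\xi\cdot y}\,\E e^{i\Lambda(\xi)}\,d\xi+o(1).
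\end{gather}
Here $\xi$ ranges over a bounded set. The prime sum $\Lambda(\xi)$ has terms $O(p^{-1/2})$. The part of degree one of the term for $p\leq Y$ is $\Re(a_pX_p)$, where, with $u=\eta\log p$,
$$a_p=p^{-1/2}\sum_j\chi_j(p)\big((\xi_j-in_j)e^{-u}+b_j(u)\big),\qquad b_j(u)=\sum_l\alpha_{jl}(e^{-uw_l}-e^{-u}).$$
We have $b_j(u)\ll\min(u,e^{-\delta u})$, so $\sum_p|b_j(u)|/p\ll1$. Also $\sum_{p\leq Y}\chi_j(p)\overline{\chi_{j'}(p)}p^{-1-2\eta}$ equals $V+O(1)$ if $j=j'$ and is $O(1)$ otherwise. Applying \eqref{cf} to all large $p$, we get
\begin{gather}\label{dom}
\E e^{i\Lambda(\xi)}\ll\exp\big(-cV(|\xi|^2+|n|^2)\big).
\end{gather}
Thus \eqref{char} tends to zero if $n\neq0$.

Let $n=0$ and $\xi=x/\sqrt V$ with $x$ fixed. The terms of $\Lambda(\xi)$ are now $O(p^{-1/2}(V^{-1/2}+\eta\log p))$, so they tend to zero uniformly. The higher prime powers contribute $o(1)$ to the variance. By the prime number theorem in progressions the variance is
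$$\frac12\sum_{p\leq Y}|a_p|^2+o(1)=\frac{|x|^2}2+\frac12\sum_j\int_0^\infty|b_j(u)|^2\frac{du}u+o(1).$$
Frullani's integral gives
$$\int_0^\infty(e^{-uz}-e^{-u})(e^{-u\overline w}-e^{-u})\frac{du}u=\log\frac{(z+1)(\overline w+1)}{2(z+\overline w)}=\E\,G(z)\overline{G(w)},$$
and $\E\,G(z)G(w)=0$. So the second term in the variance is the variance of $\Gamma=\Re\sum\alpha_{jl}G_j(w_l)$. The central limit theorem gives $\E e^{i\Lambda(\xi)}\to e^{-|x|^2/4}\E e^{i\Gamma}$. By \eqref{dom} and dominated convergence, \eqref{char} tends to
$$\pi^{J/2}\hat\omega(-\xi_0)\,\E e^{i\Gamma}\int e^{-ix\cdot\upsilon-|x|^2/4}dx=e^{-|\upsilon|^2}\,\E e^{i\Gamma}\int\omega(x)e^{i\xi_0\cdot x}dx .$$
This is the characteristic function of the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Joint}]
By \eqref{b1} and \eqref{c1}, $\max_{D_1}|L_je^{-P_j}-1|$ tends to zero in $\nu_T$-measure. Lemma \ref{L7} then shows that the image of $\nu_T$ under $(S-y,(e^{-y_j}L_j)_j)$ converges weakly to the image of the limit measure under
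$$(x,\theta,(G_j)_j)\mapsto\big(x,(e^{x_j+i\theta_j+G_j})_j\big).$$
We integrate the bounded function
$$(x,(F_j)_j)\mapsto\frac{\one(|x|\leq R)}{\omega(x)}\prod_j\one\Big(\max_{K_j}|F_j-f_j|<\varepsilon_j\Big).$$
By Theorem \ref{Const} i) its points of discontinuity form a null set for the limit. Hence $(\pi V)^{J/2}\PP_T(t\in\cT,\ |S-y|\leq R)$ converges to
$$e^{-|\upsilon|^2}\int_{|x|\leq R}\ \prod_{j=1}^J\p{\frac1{2\pi}\int_0^{2\pi}\PP\Big(\max_{K_j}\big|e^{x_j+i\theta+G}-f_j\big|<\varepsilon_j\Big)d\theta}dx .$$
As $R\to\infty$ this tends to $e^{-|\upsilon|^2}\prod_j\kappa(K_j,f_j,\varepsilon_j)$, and by Lemma \ref{L6} the rest of $\cT$ is negligible.
\end{proof}

\section{Open problems and further research}

Theorems \ref{Main} and \ref{Sharp} locate the scale at which universality ends, but they do not describe what happens at that scale. If $\eta=A_0/\log T$ and the Riemann hypothesis holds, the formula in the proof of Theorem \ref{Sharp} shows that a nonvanishing function which can be approximated on a disc in $\HH$ satisfies $\Re f'/f\geq-A_0/2$ there. It would be interesting to determine all such functions. This seems to need information on the local distribution of the zeros. For the same reason our method does not reach Ramachandra's conjecture.

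Our sets have diameter comparable to their distance from the critical line. One may instead keep the size fixed and ask, for example, how fast a vertical segment of length one can approach the line. We expect that the approximating shifts are then much rarer.

The only step in which the degree of the $L$-functions matters in a serious way is Lemma \ref{L3}. For $L$-functions of degree two it should be possible to replace it by a twisted second moment. For higher degree an unconditional result would need a new idea.

\begin{thebibliography}{99}

\bibitem{AnderssonLav} J. Andersson, Lavrent'ev's approximation theorem with nonvanishing polynomials and universality of zeta-functions, in \emph{New directions in value-distribution theory of zeta and $L$-functions}, Shaker Verlag, Aachen, 2009, 7--10.

\bibitem{Andersson} J. Andersson, Mergelyan's approximation theorem with nonvanishing polynomials and universality of zeta-functions, \emph{J. Approx. Theory} 167 (2013), 201--210.

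\bibitem{AnderssonNon} J. Andersson, Non universality on the critical line, arXiv:1207.4927.

\bibitem{ABR} L.-P. Arguin, P. Bourgade and M. Radziwi\l\l, The Fyodorov--Hiary--Keating conjecture I, II, arXiv:2007.00988, arXiv:2307.00982.

\bibitem{Bagchi} B. Bagchi, \emph{The statistical behaviour and universality properties of the Riemann zeta-function and other allied Dirichlet series}, Ph.D. thesis, Indian Statistical Institute, Calcutta, 1981.

\bibitem{Christ} T. Christ, \emph{Value-distribution of the Riemann zeta-function and related functions near the critical line}, Dissertation, W\"urzburg, 2013, arXiv:1405.1553.

\bibitem{GS} R. Garunk\v{s}tis and J. Steuding, On the roots of the equation $\zeta(s)=a$, \emph{Abh. Math. Semin. Univ. Hambg.} 84 (2014), 1--15.

\bibitem{HaLee} J. Ha and Y. Lee, The $a$-values of the Riemann zeta function near the critical line, \emph{J. Math. Anal. Appl.} 464 (2018), 838--863.

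\bibitem{Harper} A. J. Harper, Sharp conditional bounds for moments of the Riemann zeta function, arXiv:1305.4618.

\bibitem{HKO} C. P. Hughes, J. P. Keating and N. O'Connell, On the characteristic polynomial of a random unitary matrix, \emph{Comm. Math. Phys.} 220 (2001), 429--451.

\bibitem{Khrushchev} S. Khrushchev, Mergelyan's theorem for zero free functions, \emph{J. Approx. Theory} 169 (2013), 1--6.

\bibitem{KN} E. Kowalski and A. Nikeghbali, Mod-Gaussian convergence and the value distribution of $\zeta(1/2+it)$ and related quantities, \emph{J. London Math. Soc.} (2) 86 (2012), 291--319.

\bibitem{LLR} Y. Lamzouri, S. Lester and M. Radziwi\l\l, An effective universality theorem for the Riemann zeta function, \emph{Comment. Math. Helv.} 93 (2018), 709--736.

\bibitem{Lavrik} A. F. Lavrik, The approximate functional equation for Dirichlet $L$-functions, \emph{Trudy Moskov. Mat. Ob\v{s}\v{c}.} 18 (1968), 91--104.

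\bibitem{Lee} Y. Lee, Discrepancy bounds for the distribution of $L$-functions near the critical line, preprint, 2023.

\bibitem{Lester} S. Lester, The distribution of the logarithmic derivative of the Riemann zeta-function, \emph{Q. J. Math.} 65 (2014), 1319--1344.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, Hilbert's inequality, \emph{J. London Math. Soc.} (2) 8 (1974), 73--82.

\bibitem{RS1} M. Radziwi\l\l\ and K. Soundararajan, Moments and distribution of central $L$-values of quadratic twists of elliptic curves, \emph{Invent. Math.} 202 (2015), 1029--1068.

\bibitem{RS2} M. Radziwi\l\l\ and K. Soundararajan, Selberg's central limit theorem for $\log|\zeta(1/2+it)|$, \emph{Enseign. Math.} 63 (2017), 1--19.

\bibitem{SW} E. Saksman and C. Webb, The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line, \emph{Ann. Probab.} 48 (2020), 2680--2754.

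\bibitem{Titchmarsh} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\bibitem{Voronin} S. M. Voronin, A theorem on the ``universality'' of the Riemann zeta-function, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 39 (1975), 475--486.

\end{thebibliography}

\end{document}
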